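# Batchelor's law, mode by mode, for the stochastic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Batchelor predicted that a passive scalar stirred by a smooth flow has variance of order $|k|^{-d}$ in each Fourier mode, up to the diffusive scale. So far this has been proved only after summing over balls or annuli. We prove it for individual modes, for the two-dimensional Navier–Stokes equations with finitely many randomly forced modes. We obtain the exact asymptotics, uniformly in the diffusivity, including the constant and the profile of the dissipation range.

## 1. Introduction

### Setting

Give $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$ its normalised measure, and write $\|\cdot\|$ for the $L^2$ norm. Scalars and vorticities have mean zero. Let $(\omega_t)_{t\in\mathbb R}$ be the stationary solution of
$$d\omega+u\cdot\nabla\omega\,dt=\nu\Delta\omega\,dt+\sum_{j\in F}c_je_j\,dW^j,\qquad u=\nabla^\perp\Delta^{-1}\omega .$$
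Here $\nu>0$ is arbitrary, $F=-F\subset\mathbb Z^2\setminus\{0\}$ is finite, $c_j\ne0$, and $e_j,e_{-j}$ are the sine and cosine of $j\cdot x$. We assume:

**(F)** $F$ contains two vectors of different lengths, and $F\setminus L$ generates $\mathbb Z^2$ for every line $L$ through $0$.

For example, any $F\supset\{\pm(1,0),\pm(0,1),\pm(1,1)\}$ satisfies (F). The stationary law is unique [HM].

For $\kappa\in[0,1]$, let
$$dg+u\cdot\nabla g\,dt=\kappa\Delta g\,dt+b\,d\beta,\qquad g_0=0,$$
where $b\neq0$ is smooth and $\beta$ is an independent Brownian motion. Put
$$\chi=\|b\|^2,\qquad \Gamma_\kappa(k)=\lim_{t\to\infty}\mathbb E|\hat g_t(k)|^2 .$$
Batchelor's law [B] is the prediction $\Gamma_\kappa(k)\asymp\chi|k|^{-2}$ for $1\ll|k|\lesssim\kappa^{-1/2}$.

### Previous results

- Bedrossian, Blumenthal and Punshon-Smith [BBP] proved the cumulative law $\sum_{|k|\le N}\Gamma_\kappa(k)\asymp\log N$ for Navier–Stokes with nondegenerate forcing.
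- Cooperman and Rowan [CR1] proved the cumulative law for finitely many forced modes and $\kappa=0$.
- For flows that mix exponentially uniformly in $\kappa$, Cooperman and Rowan [CR2] obtained two-sided bounds on annuli of large fixed width, outside a set of radii of small logarithmic density. For bounded band-limited velocities their lower bound has no exceptional radii.
- Liss and Mattingly [LM] and Blumenthal and Cooperman [BC] proved cumulative laws with deterministic sources, for particular shear flows.

The cumulative law allows very uneven spectra [BH, BC]. Liss and Mattingly wrote in 2026 that "the mode-wise law has yet to be proven in any rigorous mathematical setting."

### The result

The characteristics of the scalar equation in phase space are
$$\dot x=u_t(x),\qquad \dot\xi=-(\nabla u_t(x))^{T}\xi .$$
Write $\xi=e^\ell\theta$ with $\theta\in S^1$. Then $Z_t=(\omega_t,x_t,\theta_t)$ is a Markov process, and $\dot\ell=\mathcal H(Z):=-\theta\cdot\nabla u(x)\theta$. By [CR1], $Z$ has a unique stationary law $\pi$, and the Lagrangian Lyapunov exponent $\lambda=\int\mathcal H\,d\pi$ is positive. For the two-sided stationary process, set
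$$I=\int_{-\infty}^0\exp\Big(-2\int_t^0\mathcal H(Z_s)\,ds\Big)dt .$$
This is almost surely finite by the ergodic theorem.

**Theorem 1.** *Assume (F). There is a continuous, strictly positive function $\Phi$ on $S^1\times[0,\infty)$ such that*
$$\Phi(\theta,\sigma)\,d\theta=\mathbb E\big[e^{-2\sigma I};\ \theta_0\in d\theta\big]\tag{1}$$
*and*
$$\lim_{|k|\to\infty}\ \sup_{\kappa\in[0,1]}\ \Big|\,|k|^2\,\Gamma_\kappa(k)-\frac\chi\lambda\,\Phi\Big(\frac k{|k|},\kappa|k|^2\Big)\Big|=0 .\tag{2}$$

In particular, for every $A$ there are $c,C,N_0>0$, independent of $\kappa$, such that
$$c\chi|k|^{-2}\le\Gamma_\kappa(k)\le C\chi|k|^{-2}\qquad\text{for every }k\in\mathbb Z^2\text{ with }N_0\le|k|\le A\kappa^{-1/2}.$$
This is the mode-wise law. Since $\int\Phi(\theta,0)\,d\theta=1$, summing (2) also identifies the constant in the cumulative law:
$$\sum_{|k|\le N}\Gamma_\kappa(k)\sim\frac\chi\lambda\log N\qquad(N\to\infty,\ \kappa N^2\le1).$$
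The viscosity is fixed throughout, and no rate is claimed in (2).

### The idea

The method comes from Mattingly, Suidan and Vanden-Eijnden [MSV], who studied the formally conservative chain
$$\dot a_n=(n-1)a_{n-1}-na_{n+1}+\mathbf 1_{n=1}\dot W .$$
They solve it by characteristics. The unforced pulse $\tanh^{n-1}t/\cosh t$ travels to $n\asymp e^{2t}$. The stationary variance of $a_n$ is the time integral of the squared pulse, which is $1/(2n-1)$. The constant is the one for which the flux to infinity equals the input.

Here too the spectrum is the time integral of a squared pulse. There is no explicit solution, so we replace it by a Liouville theorem: up to a constant, the characteristics carry only one steady state with bounded energy per octave (Section 4). The flux identity then bounds the energy per octave and fixes the constant (Sections 5 and 6). Integration by parts in the noise passes from averages to single modes (Section 7).

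Formulas like (2) have been derived heuristically in physics; see [AFOG, FGV]. Section 4 uses the Fourier method of Markov renewal theory, due to Nagaev and Guivarc'h. Section 5 uses the semiclassical measures of Gérard and Lions–Paul.

## 2. Quoted results

The state space for $\omega$ is $H^4$. Let $V(\omega)=\exp(a_1\|\omega\|^2+a_2\|\omega\|_{H^4}^{1/3})$, with suitable small $a_1,a_2>0$.

Let $R$ be a random variable depending on $\omega_0$ and on the noise in $[0,2]$. Call it **tame** if
$$\mathbb E_{\omega_0}|R|^p\le C_{p,\eta}V(\omega_0)^\eta\qquad\text{for all }p<\infty,\ \eta>0 .$$
For families, the constants must be uniform. Sums and products of tame variables are tame. The letter $R$ denotes a tame variable that may change from line to line.

Let $S_{s,t}$ be the propagator of $\partial_t\varphi+u\cdot\nabla\varphi=\kappa\Delta\varphi$, and let $S^0_{s,t}$ be the one for $\kappa=0$. Let $P_t$ be the semigroup of $(\omega_t,x_t,\xi_t)$. This is the "tangent process" of [CR1], because $\xi^\perp$ solves the tangent equation. We use four results of [CR1].

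**(A) Moments** ([CR1, §2.2]). For all $n$ and $K$, the variables
$$\sup_{[0,2]}\|\omega_t\|_{H^4},\qquad\sup_{[1/2,2]}\|\omega_t\|_{H^n},\qquad\exp\Big(K\int_0^2\big(\|\nabla u_t\|_\infty+\|\omega_t\|_{H^1}^{4/3}\big)dt\Big)$$
are tame. For some $\delta_0<1$, $\mathbb E V(\omega_t)^p\le CV(\omega_0)^{\delta_0p}$ for $t\ge1$ and $0<p\le4$.

**(B) Mixing** ([CR1, Theorem 1.2]). $\mathbb E_{\omega_0}\|S^0_{0,t}f\|_{H^{-1}}^2\le CV(\omega_0)e^{-ct}\|f\|^2$.

**(C) Chaos.** The stationary law $\pi$ is unique, and $\lambda>0$.

**(D) Smoothing** ([CR1, Theorem 5.23], for the tangent process). For $\eta,\gamma\in(0,1)$ there is $C$ such that, for Fréchet differentiable $a$ and at points with $|\xi|=1$,
$$\|\nabla P_1a\|\le V^\eta\Big(C\sqrt{P_1|a|^2}+\gamma\sqrt{P_1\|\nabla a\|^2}\Big).$$

We record some consequences. By (A), stationary laws integrate $V^4$. By Cauchy–Schwarz, with $\delta=(1+\delta_0)/2<1$,
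$$\mathbb E_{\omega_0}\big[|R|\,V(\omega_1)^p\big]\le C_RV(\omega_0)^{\delta p}\qquad(1\le p\le2).\tag{3}$$

If $\zeta$ solves the linearised vorticity equation, the energy estimates and interpolation give
$$\tfrac d{dt}\|\zeta\|^2\le C\|\omega\|_{H^1}^{4/3}\|\zeta\|^2,\qquad \tfrac d{dt}\|\zeta\|_{H^n}^2\le C\|\omega\|_{H^n}^{2n+2}\|\zeta\|^2\quad(n\ge2).$$
So the linearised propagator has tame norm on $H^4$ for times in $[0,1]$, and on every $H^n$ for times in $[1/2,1]$.

Energy estimates and duality also show that $S_{0,t}$, $t\le1$, has tame norm on $H^{-1}$, $H^1$ and $H^2$, uniformly in $\kappa$.

## 3. The pulse and its low modes

Let $\varphi_t=S_{0,t}b$. The Itô isometry, stationarity and the energy identity give
$$\Gamma_\kappa(k)=\int_0^\infty\mathbb E|\hat\varphi_t(k)|^2dt,\qquad 2\kappa\int_0^\infty\|\nabla\varphi_t\|^2dt\le\chi .\tag{4}$$
Let $q(\xi)=\min(|\xi|,|\xi|^{-1})$. For $N\ge1$ define
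$$\|f\|_{(N)}^2=\sum_kq(k/N)^2|\hat f(k)|^2,\qquad \mathcal E_\kappa(N)=\int_0^\infty\mathbb E\|\varphi_t\|_{(N)}^2dt .$$
Thus $\mathcal E_\kappa(N)$ measures the energy near frequency $N$. Splitting $f$ at $|k|=N$ and using the $H^{\pm1}$ bounds gives
$$\|S_{0,t}f\|_{(N)}\le R\|f\|_{(N)}\qquad(t\le1).\tag{5}$$

**Lemma 2.** *Let $Y_t$ be one of $\kappa\|\nabla\varphi_t\|^2$, $\|\kappa\Delta\varphi_t\|^2$, $\|\varphi_t\|_{(N)}^2$. Let $G_t$ be either $V(\omega_t)$ or a nonnegative tame variable shifted to the interval $[t-1,t+1]$. Then, uniformly in $\kappa$ and $N$,*
$$\int_0^\infty\mathbb E\,G_tY_t\,dt\le C_G\Big(Y_0+\int_0^\infty\mathbb EY_t\,dt\Big).$$

*Proof.* In each case $Y$ grows by at most a tame factor over a unit of time. So the interval $[0,1]$ contributes at most $CY_0$. By the Markov property and (3),
$$\mathbb E\,V(\omega_{t+1})Y_{t+1}\le C\,\mathbb E\,V(\omega_t)^\delta Y_t\le\tfrac12\mathbb E\,V(\omega_t)Y_t+C\,\mathbb EY_t .$$
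Iterating proves the claim for $G_t=V(\omega_t)$. For tame $G$ and $t\ge1$, use $\mathbb E\,G_tY_t\le C\,\mathbb E\,V(\omega_{t-1})Y_{t-1}$. ∎

**Lemma 3.** *For $\kappa\in[0,1]$ and $N\geq1$, $\ \mathcal E_\kappa(N)\le\min\big(CN^2,\ \chi/(2\kappa N^2)\big)$.*

*Proof.* The second bound follows from (4). Since $\mathcal E_\kappa(N)\le N^2\mathcal E_\kappa(1)$, it remains to bound $\mathcal E_\kappa(1)$. The $H^1$ energy identity, multiplied by $\kappa$, gives
$$\int_0^\infty\|\kappa\Delta\varphi_t\|^2dt\le\tfrac\kappa2\|\nabla b\|^2+\int_0^\infty\|\nabla u_t\|_\infty\,\kappa\|\nabla\varphi_t\|^2dt .$$
By (4) and two applications of Lemma 2, $\int_0^\infty\mathbb E\,V(\omega_t)\|\kappa\Delta\varphi_t\|^2dt\le C$.

Now write $\varphi_t=S^0_{0,t}b+\int_0^tS^0_{s,t}\,\kappa\Delta\varphi_s\,ds$. Apply (B), conditionally on the past at time $s$:
$$\big(\mathbb E\|\varphi_t\|_{H^{-1}}^2\big)^{1/2}\le Ce^{-ct/2}+C\int_0^te^{-c(t-s)/2}\big(\mathbb E\,V(\omega_s)\|\kappa\Delta\varphi_s\|^2\big)^{1/2}ds .$$
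Young's convolution inequality gives $\mathcal E_\kappa(1)\le C$. ∎

## 4. A Liouville theorem

Let $\mathcal Z=H^4\times\mathbb T^2\times S^1$, and identify $(\omega,x,\xi)$ with $(z,\ell)\in\mathcal Z\times\mathbb R$. The semigroup $P_t$ commutes with translations in $\ell$. Call a positive measure $m$ on $\mathcal Z\times\mathbb R$ **admissible** if
$$\sup_r\int V\,\mathbf 1_{[r,r+1]}(\ell)\,dm<\infty .$$

**Proposition 4.** *If $m$ is admissible and $mP_t=m$ for all $t$, then $m=c\,\pi\otimes d\ell$ for some $c\ge0$.*

We first describe two controls. The noise is additive, so the solution is a $C^1$ function of its initial point and of the continuous driving path. Wiener measure has full support. Hence the support of a measure invariant at time one is preserved by every controlled trajectory of duration one.

**Control 1.** With zero forcing, $\omega_t\to0$ exponentially in $H^4$. So $(\omega_t,x_t,\xi_t)$ converges to some $(0,x_*,\xi_*)$ with $\xi_*\ne0$.

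**Control 2.** Let $j\in F$, and let $\alpha$ be smooth and supported in a short time interval. The shear $u=\alpha(t)\,j^\perp\sin(j\cdot(x-x_*))$ solves the Navier–Stokes equation with a control that is linear in $\alpha$. It starts and ends at $\omega=0$, fixes $x_*$, and acts on $\xi$ by
$$\xi\mapsto\xi-\Big(\int\alpha\Big)(j^\perp\cdot\xi)\,j .\tag{6}$$
These maps generate $SL_2(\mathbb R)$. So $(0,x_*,\xi_*)$ can be steered to any $(0,x_*,\xi)$ with $\xi\neq0$, in any positive time.

*Proof of Proposition 4.* Let $\mathcal B$ be the Banach space of complex $C^1$ functions on $\mathcal Z$ with finite norm $\|f\|_{\mathcal B}=\sup V^{-1}(|f|+\|\nabla f\|)$. For $\tau\in\mathbb R$, put
$$L_\tau f(z)=\mathbb E_z\big[e^{i\tau(\ell_1-\ell_0)}f(Z_1)\big].$$
The increment $\ell_1-\ell_0$ and the derivative of $(Z_1,\ell_1)$ in $z$ are tame. By (3) we may differentiate under the expectation. Thus $L_\tau$ is bounded on $\mathcal B$, and is smooth in $\tau$ in operator norm.

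*Step 1: $1-L_\tau$ is Fredholm of index zero.* Apply (D) with $\eta=1-\delta$ to $a=e^{i\tau\ell}f(z)$. We have $\|\nabla a\|\le C_\tau\|f\|_{\mathcal B}V(1+|\xi|^{-1})$, and $|\xi_1|^{-1}$ is tame when $|\xi_0|=1$. So (3) gives
$$\|L_\tau f\|_{\mathcal B}\le C_\tau\gamma\|f\|_{\mathcal B}+C_\gamma\sup V^{-\delta}\sqrt{P_1|f|^2}.$$
The set $\mathcal Z_K=\{\|\omega\|_{H^5}\le K\}$ is compact in $\mathcal Z$. By (3) with $R=\|\omega_1\|_{H^5}$,
$$\sqrt{P_1|f|^2}\le\sup_{\mathcal Z_K}|f|+CK^{-1/2}V^\delta\|f\|_{\mathcal B}.$$
Choose $\gamma$ small and then $K$ large. This gives
$$\|L_\tau f\|_{\mathcal B}\le\tfrac18\|f\|_{\mathcal B}+C\sup_{\mathcal Z_K}|f| .$$
By Arzelà–Ascoli, the image of the unit ball is covered by finitely many balls of radius $\frac12$. By Nussbaum's formula [N], the essential spectral radius of $L_\tau$ is at most $\frac12$. This proves Step 1.

*Step 2: $1-L_\tau$ is injective for $\tau\ne0$.* Suppose $L_\tau f=f$ and $f(z_0)\neq0$. By (A), the laws of $Z_n$ started at $z_0$ are tight, and $V$ is uniformly integrable under them. Let $\pi'$ be a limit point of their Cesàro averages. It is invariant at time one. Since $|f|\le P_1|f|$, we have $\int|f|\,d\pi'\ge|f(z_0)|>0$. Also
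$$\mathbb E_{\pi'}\big|e^{i\tau(\ell_1-\ell_0)}f(Z_1)-f(Z_0)\big|^2=2\int|f|^2d\pi'-2\operatorname{Re}\int\bar f\,L_\tau f\,d\pi'=0 .$$
By continuity, $e^{i\tau\ell}f(z)$ is conserved at integer times along every controlled trajectory that starts in $\operatorname{supp}\pi'$.

Apply Control 1 from a point of the support where $f\neq0$. We obtain $z_*=(0,x_*,\theta_*)\in\operatorname{supp}\pi'$ with $f(z_*)\ne0$. Control 2 returns to $z_*$ with any prescribed increment $s$ of $\ell$. So $e^{i\tau s}=1$ for all $s$, a contradiction.

*Step 3: conclusion.* By Steps 1 and 2, $(1-L_\tau)^{-1}$ exists and is smooth in $\tau\ne0$. For $f\in\mathcal B$ and $\rho\in C_c^\infty(\mathbb R\setminus\{0\})$, set
$$U(z,\ell)=\int e^{i\tau\ell}\rho(\tau)\,\big[(1-L_\tau)^{-1}f\big](z)\,d\tau .$$
Two integrations by parts give $|U|\le CV/(1+\ell^2)$, so $U$ is $m$-integrable. Moreover,
$$U-P_1U=f(z)\int e^{i\tau\ell}\rho(\tau)\,d\tau ,$$
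and the left side has $m$-integral zero.

Hence the $\ell$-marginal of $f\,m$ has Fourier transform supported at $0$, so it has a polynomial density. Its mass on unit intervals is bounded, so the density is constant. As $f$ is arbitrary, $m=\pi''\otimes d\ell$ for a finite measure $\pi''$. This measure is stationary for $Z$, so it is a multiple of $\pi$ by (C). ∎

## 5. High-frequency limits

For $\sigma\ge0$ define the damped semigroup
$$P^\sigma_ta=\mathbb E\Big[a(\omega_t,x_t,\xi_t)\exp\Big(-2\sigma\int_0^t|\xi_s|^2ds\Big)\Big].$$
A **cutoff** is a smooth $\psi:\mathbb R\to[0,1]$ that equals $1$ near $-\infty$ and $0$ near $+\infty$.

**Proposition 5.** *Let $N_n\to\infty$, $\kappa_nN_n^2\to\sigma<\infty$, $M_n\ge1$ and $\chi/M_n\to J$. Suppose $\sup_N\mathcal E_{\kappa_n}(N)\le CM_n$. Then, along a subsequence, there is an admissible $m$ with the following properties.*

1. *If $a$ is continuous on $\mathbb R^2\setminus\{0\}$ and $|a|\le Cq^2$, then $M_n^{-1}\sum_ka(k/N_n)\Gamma_{\kappa_n}(k)\to\int a(\xi)\,dm$.*
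2. *$mP_t^\sigma=m$ for all $t\geq0$.*
3. *For every cutoff $\psi$, the flux identity holds:*
$$J=-\int\mathcal H\,\psi'(\ell)\,dm+2\sigma\int e^{2\ell}\psi(\ell)\,dm .\tag{7}$$

*Proof.* Write $N=N_n$, $h=1/N$, and $[\![Y]\!]=M_n^{-1}\int_0^\infty\mathbb EY_t\,dt$. Let $\Pi_L$ be the projection onto $N/L\le|k|\le LN$. Applying Lemma 2 to each dyadic shell gives, for $G$ as in that lemma,
$$[\![\,G\|\varphi\|_{(N)}^2]\!]\le C_G,\qquad[\![\,G\|(1-\Pi_L)\varphi\|_{(N)}^2]\!]\le C_GL^{-2}.\tag{8}$$

*Construction of $m$.* Fix a nonzero $w\in C_c^\infty(\mathbb R^2)$. Let $w_{x,\xi}$ be the periodisation of the wave packet
$$y\mapsto h^{-1/2}w\big((y-x)/\sqrt h\big)e^{i\xi\cdot(y-x)/h}.$$
Let $\mu_f=ch^{-2}|\langle f,w_{x,\xi}\rangle|^2dx\,d\xi$, with $c$ chosen so that the total mass is $\|f\|^2$. Its $\xi$-marginal has density
$$\sum_k|\hat f(k)|^2\,h^{-1}\rho_0\big((\xi-hk)/\sqrt h\big)$$
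for a Schwartz probability density $\rho_0$. Since $|hk|\ge h$ and $\rho_0$ decays rapidly, for $a\in C_c(\mathbb R^2\setminus\{0\})$ we have
$$\int a\,d\mu_f=\sum_ka(hk)|\hat f(k)|^2+o(1)\|f\|_{(N)}^2,\tag{9}$$
uniformly in $f$.

Define measures $m_n$ by $\int a\,dm_n=[\![\int a(\omega_t,x,\xi)\,d\mu_{\varphi_t}]\!]$. Use (9), and (8) with $G_t=\|\omega_t\|_{H^5}$ and with $G_t=V(\omega_t)$. They show that the $m_n$ are bounded and tight on every bounded range of $\ell$. A subsequence therefore converges to a measure $m$. The convergence holds against continuous functions that have bounded support in $\ell$ and are $O(1+\|\omega\|_{H^4})$.

Lemma 2 at frequency $e^rN$, together with (9), shows that $m$ is admissible. Assertion 1 follows from (9) and the tail bound in (8).

*Negligible errors.* Let $Q_{n,t}$ be sesquilinear forms that depend on the velocity on $[t,t+1]$. Suppose that:

- $|Q_{n,t}(f,f')|\le G_t\|f\|_{(N)}\|f'\|_{(N)}$ with $G$ tame;
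- for some fixed $d_0$ and every $K$, the $L^2$ norm of $Q_{n,t}$ tends to $0$ uniformly on the event $\{\sup_{[t,t+1]}\|u\|_{C^{d_0}}\le K\}$.

Then
$$[\![\,|Q_{n,t}(\varphi_t,\varphi_t)|\,]\!]\to0 .\tag{10}$$
Indeed, by (8), the complement of the event contributes $O(1/K)$. Replacing $\varphi$ by $\Pi_L\varphi$ costs $O(1/L)$. What remains is $o(1)L^2$.

We also use standard semiclassical calculus [Z]. For $a\in C_c^\infty$, with errors measured in the norm of operators or forms on $L^2$,
$$\begin{aligned}\textstyle\int a\,d\mu_f&=\langle \mathrm{Op}_h(a)f,f\rangle+O(\sqrt h),\\ [u\cdot\nabla,\mathrm{Op}_h(a)]&=\mathrm{Op}_h\big(u\cdot\nabla_xa-(\nabla u)^T\xi\cdot\nabla_\xi a\big)+O(h),\\ h^2\big(\Delta\,\mathrm{Op}_h(a)+\mathrm{Op}_h(a)\,\Delta\big)&=-2\,\mathrm{Op}_h(|\xi|^2a)+O(h).\end{aligned}\tag{11}$$
The constants depend on the support of $a$ and on finitely many derivatives of $a$ and $u$.

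*Invariance.* Fix $s\in[0,1]$. Let $a=a'(\omega)a''(x,\xi)$, where $a'\geq0$ is bounded and continuous, and $a''\geq0$ is smooth with compact support in $\{\xi\ne0\}$. Given the velocity path, follow the characteristic that starts at $(x,\xi)$ at time $t$, and put
$$\tilde a(x,\xi)=a(\omega_{t+s},x_{t+s},\xi_{t+s})\exp\Big(-2\sigma\int_t^{t+s}|\xi_r|^2dr\Big).$$
Let $\vartheta_K\in[0,1]$ be a continuous function of $\sup_{[t,t+1]}\|\omega\|_{H^4}$. Take it equal to $1$ below $K$, equal to $0$ above $2K$, and increasing in $K$. Where $\vartheta_K\neq0$, the symbol $\tilde a$ is supported in a fixed compact subset of $\{\xi\neq0\}$.

The form
$$f\mapsto\vartheta_K\Big(\int a(\omega_{t+s},\cdot)\,d\mu_{S_{t,t+s}f}-\int\tilde a\,d\mu_f\Big)$$
satisfies the first hypothesis of (10), by (5) and (9). For the second, let $a_r$ be the transported and damped symbol at an intermediate time $r$, and let $f_r=S_{t,r}f$. By (11),
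$$\tfrac d{dr}\langle\mathrm{Op}_h(a_r)f_r,f_r\rangle=O\big(h+|\kappa_nN^2-\sigma|\big)\|f\|^2 .$$
So (10) applies.

By the Markov property, the conditional expectation of $\vartheta_K\tilde a$ at time $t$ is a function $a^K(\omega_t,x,\xi)$. It is bounded and continuous, has bounded support in $\ell$, and increases to $P_s^\sigma a$ as $K\to\infty$.

Removing $\vartheta_K$ from the first term of the form costs $O(1/K)$, by (5) and (8). Shifting time by $s$ costs $O(N^{-2})$, because $\mathbb E\|\varphi_t\|_{(N)}^2\le CN^{-2}$ for $t\le1$. Hence $\int a\,dm=\int a^Kdm+O(1/K)$. Letting $K\to\infty$ proves assertion 2.

*Flux.* Let $\Psi$ be the Fourier multiplier $\Psi(k)=\psi(\log|hk|)$. Then
$$\tfrac d{dt}\langle\Psi\varphi,\varphi\rangle=\langle[u\cdot\nabla,\Psi]\varphi,\varphi\rangle-2\kappa_n\sum_k|k|^2\Psi(k)|\hat\varphi(k)|^2 .\tag{12}$$
The commutator has matrix entries $i\,\hat u(k-l)\cdot l\,(\Psi(l)-\Psi(k))$. We claim that they are bounded by
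$$C|k-l|^3|\hat u(k-l)|\,q(hk)\,q(hl).$$
If $|k-l|\le cN$, a nonzero entry has $|k|\asymp|l|\asymp N$, and the mean value theorem gives the bound. Otherwise, a nonzero entry has $|k|,|l|,N\le C|k-l|$. Then $q(hk),q(hl)\ge c/|k-l|$, which gives the bound again.

By this claim, Young's inequality and (11), the form $\langle[u\cdot\nabla,\Psi]f,f\rangle-\int\mathcal H\psi'\,d\mu_f$ satisfies the hypotheses of (10).

By Lemma 3, $\mathbb E\langle\Psi\varphi_t,\varphi_t\rangle$ is integrable in $t$, so it tends to $0$ along a sequence of times. Take expectations in (12), integrate over $[0,\infty)$ and divide by $M_n$. Since $\langle\Psi b,b\rangle\to\chi$, the limit is (7). The last term converges by assertion 1. ∎

## 6. The flux determines the limit

For $m=c\,\pi\otimes d\ell$ and $\sigma=0$, identity (7) reads $J=c\lambda$.

**Proposition 6.** $\sup_{\kappa\in[0,1]}\sup_{N\ge1}\mathcal E_\kappa(N)<\infty$.

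*Proof.* By Fatou's lemma it suffices to treat $\kappa>0$. Then $\mathcal E_\kappa$ is continuous and tends to $0$ at infinity, so it attains its maximum.

Suppose that $M_n=\max_N\mathcal E_{\kappa_n}(N)=\mathcal E_{\kappa_n}(N_n)\to\infty$. Lemma 3 forces $N_n\to\infty$ and $\kappa_nN_n^2\to0$. Proposition 5 gives an admissible $P_t$-invariant measure $m$ with $\int q^2dm=1$ and $J=0$. By Proposition 4, $m=c\,\pi\otimes d\ell$ with $c>0$. Then $0=J=c\lambda>0$, a contradiction. ∎

We may now take $M_n=1$ and $J=\chi$ in Proposition 5. Define the measure $m_\sigma$ by
$$\int a\,dm_\sigma=\mathbb E\int_{\mathbb R}a(Z_0,\ell)\exp(-2\sigma e^{2\ell}I)\,d\ell .\tag{13}$$
By stationarity and a translation in $\ell$, the measure $(\pi\otimes d\ell)P_T^\sigma$ is given by the same formula, with the integral defining $I$ restricted to $[-T,0]$. So it decreases to $m_\sigma$ as $T\to\infty$.

**Proposition 7.** *If $M_n=1$, every limit in Proposition 5 equals $(\chi/\lambda)\,m_\sigma$.*

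*Proof.* We remove the damping and apply Proposition 4. Since $m=mP_T^\sigma\le mP_T$, the measures $m^T=mP_T$ increase with $T$. Put $\varrho=m^1-m\ge0$. By invariance and (4), its total mass is
$$\int(1-P_1^\sigma1)\,dm=\int_0^1\!\!\int P_s^\sigma(2\sigma|\xi|^2)\,dm\,ds=2\sigma\int|\xi|^2dm\le\chi .$$
For integer $T$ we have $m^T=m+\sum_{0\le i<T}\varrho P_i$.

Since $e^{|\ell_1-\ell_0|}$ is tame, (3) gives
$$P_1\big[(1+\|\omega\|_{H^5})V\,\mathbf 1_{[r,r+1]}\big]\le CV^\delta e^{-|\ell-r|}.$$
So each $m^T$ is admissible. Let $A_T=\sup_rm^T\{r\le\ell\le r+1\}$. Using $m^T\le m^TP_1$ and $V^\delta\le\varepsilon V+C_\varepsilon$, we obtain
$$\sup_r\int(1+\|\omega\|_{H^5})V\,\mathbf 1_{[r,r+1]}\,dm^T\le CA_T ,\tag{14}$$
with $C$ independent of $T$.

We claim that $A_T$ is bounded. Suppose not. Translate $m^T/A_T$ in $\ell$ so that $\{0\le\ell\le1\}$ has mass at least $\frac12$. By (14), a subsequence converges to a nonzero admissible measure. The convergence holds against continuous functions that are $O(V^\delta e^{-|\ell|})$.

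For $s\le1$, the positive measure $m^TP_s-m^T\le\varrho P_T$ has mass at most $\chi$. So the limit is $P_s$-invariant, and equals $c\,\pi\otimes d\ell$ with $c>0$.

For a cutoff $\psi$ we have $|P_1\psi-\psi|\le CV^\delta e^{-|\ell|}$. Uniformly in $T$ and over all translates of $\psi$,
$$\int(P_1\psi-\psi)\,dm^T=\int(P_1\psi-\psi)\,dm+\int(P_T\psi-\psi)\,d\varrho=O(1).$$
Divide by $A_T$ and pass to the limit. This gives $0=c\int(P_1\psi-\psi)\,d\pi\,d\ell=-c\lambda$, a contradiction. The claim follows.

By (14), $m^\infty=\lim m^T$ is admissible. It is $P_t$-invariant, so $m^\infty=c\,\pi\otimes d\ell$ for some $c\geq0$. Moreover,
$$0\le m^\infty P_T^\sigma-m=(m^\infty-m)P_T^\sigma\le(m^\infty-m)P_T=m^\infty-m^T\downarrow0 .$$
Hence $m=c\,m_\sigma$. Finally, translate $\psi$ towards $-\infty$ in (7). Since $I<\infty$ almost surely, dominated convergence gives $\chi=c\lambda$. ∎

## 7. Individual modes

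Let $X_{s,t}$ be the flow of $dX=u_t(X)\,dt+\sqrt{2\kappa}\,dB_t$, lifted to $\mathbb R^2$, where $B$ is an independent Brownian motion. Expectations and tameness now include $B$. Write $X=X^\kappa=X_{0,1}$. The flow preserves area, and
$$\widehat{S_{0,1}f}(k)=\mathbb E_B\int f(x)\,e^{-ik\cdot X(x)}dx .\tag{15}$$

Let $\mathcal D$ be the Malliavin derivative with respect to the increments of $W$ on $[\frac12,1]$, with all other randomness frozen. Call a family of random variables **regular** if the variables, and the norms of their $\mathcal D$-derivatives of each order, are tame.

The following families are regular, uniformly in $x,y,\kappa$:
$$\nabla X(x),\qquad(\nabla X(x))^{-1},\qquad\frac{X(x)-X(y)}{|x-y|},\qquad\frac{X^\kappa(x)-X^0(x)}{\sqrt\kappa}.\tag{16}$$
To see this, note that $\mathcal D^j_s\omega_t$ solves the linearised equation with value $c_je_j$ at $t=s$. Higher derivatives solve the same equation with sources that are bilinear in lower ones. By Section 2, all of them are tame in every $H^n$, uniformly in the times.

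For $\frac12\le s\le t\le1$, the derivatives of $X_{s,t}$ in $x$, in $\sqrt\kappa$ and in the noise solve linear ordinary differential equations. Their coefficient is $\nabla u$, and their sources are tame by induction. So these derivatives are tame. The map $X_{0,1/2}$ has zero $\mathcal D$-derivative and tame Lipschitz constants in $x$ and $\sqrt\kappa$. The chain rule and $\det\nabla X=1$ now give (16).

**Lemma 8.** *Let $G(x)$ be regular, uniformly in $x$. Let $r$ be the distance from $x$ to $y$ on the torus. For $k\in\mathbb Z^2\setminus\{0\}$,*
$$\Big|\mathbb E_{\omega_0}\Big[G(x)\overline{G(y)}\,e^{-ik\cdot(X(x)-X(y))}\Big]\Big|\le CV(\omega_0)(1+|k|r)^{-3}.\tag{17}$$
*Consequently,*
$$\mathbb E_{\omega_0}\Big|\int f\,G\,e^{-ik\cdot X}dx\Big|^2\le CV(\omega_0)|k|^{-2}\|f\|^2 .\tag{18}$$

*Proof.* Choose lifts with $|x-y|=r>0$. Put $\theta=k/|k|$ and $Y=\theta\cdot(X(x)-X(y))/r$. Then $Y$ is regular. We show that $\|\mathcal DY\|^{-1}$ is tame.

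Let $v_j$ be the velocity with vorticity $c_je_j$. For $p,p'\in\mathbb T^2$,
$$\sum_{j\in F}|\theta\cdot(v_j(p)-v_j(p'))|^2\asymp\sum_{j\in F}(\theta\cdot j^\perp)^2\sin^2\frac{j\cdot(p-p')}2\ \ge\ c\operatorname{dist}(p,p')^2 .\tag{19}$$
Indeed, by (F), the vectors $j$ not parallel to $\theta$ generate $\mathbb Z^2$. So the middle sum vanishes only at $p-p'=0$, and its Hessian there is positive definite. Compactness makes $c$ uniform in $\theta$.

By variation of constants, $\mathcal D_s^jX(x)=\tilde v_{j,s}(X(x))$, where
$$\tilde v_{j,s}=\int_s^1\big(\nabla X_{t,1}\,\mathcal D^j_su_t\big)\circ X_{t,1}^{-1}\,dt .$$
We have $\|\mathcal D_s^ju_t-v_j\|_{C^1}\le R(t-s)$. By the Hölder continuity of $B$, we also have $\|X_{t,1}^{\pm1}-\mathrm{id}\|_{C^2}\le R(1-t)^{1/3}$. Hence
$$\|\tilde v_{j,s}-(1-s)v_j\|_{C^1}\le R(1-s)^{4/3}.$$
The torus distance from $X(x)$ to $X(y)$ lies between $r/R$ and $Rr$. With (19), this gives, for a tame $R\ge2$,
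$$|\mathcal D_sY|\ge R^{-1}(1-s)-R(1-s)^{4/3}\ge\frac{1-s}{2R}\qquad\text{when }1-s\le(2R^2)^{-3}.$$
Squaring and integrating in $s$ shows that $\|\mathcal DY\|^{-1}$ is tame.

For regular $G'$ and $\Lambda=|k|r$, Gaussian integration by parts gives
$$\mathbb E\big[G'e^{-i\Lambda Y}\big]=\frac1{i\Lambda}\,\mathbb E\Big[\mathcal D^*\Big(\frac{G'\,\mathcal DY}{\|\mathcal DY\|^2}\Big)e^{-i\Lambda Y}\Big].$$
The divergence $\mathcal D^*$ is bounded from $\mathbb D^{n+1,p}$ to $\mathbb D^{n,p}$ for $1<p<\infty$ [Nu, §1.5]. So the new amplitude is again regular. Three integrations by parts prove (17) for $\Lambda\ge1$, and the case $\Lambda\le1$ is trivial.

Finally, (18) follows from Schur's test, since $\int(1+|k|r)^{-3}dy\le C|k|^{-2}$. ∎

**Proposition 9.** *For all $k\neq0$ and $\kappa\in[0,1]$,*
$$|k|^2\,\Gamma_\kappa(k)\le\frac C{1+\kappa|k|^2}.\tag{20}$$
*If $\kappa|k|^2\le A$ and $|k-k'|\le|k|/2$, then*
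$$|k|^2\,|\Gamma_\kappa(k)-\Gamma_\kappa(k')|\le C_A\Big(\frac{|k-k'|}{|k|}\Big)^{1/24}.\tag{21}$$

*Proof.* Let $\mathcal Q_k(\omega;f)=\mathbb E_\omega|\widehat{S_{0,1}f}(k)|^2$. By the Markov property, and the $H^2$ bound for $t\le1$,
$$\Gamma_\kappa(k)=\int_0^\infty\mathbb E\,\mathcal Q_k(\omega_t;\varphi_t)\,dt+O(|k|^{-4}).\tag{22}$$

Split $f=f_1+\operatorname{div}f_2$. Here $f_1$ contains the frequencies of size at most $|k|$, and $f_2=\nabla\Delta^{-1}(f-f_1)$. Integration by parts in space gives
$$k\int f_1e^{-ik\cdot X}=-i\int(\nabla X)^{-T}\nabla f_1\,e^{-ik\cdot X},\qquad\int\operatorname{div}f_2\,e^{-ik\cdot X}=i\int k\cdot(\nabla X\,f_2)\,e^{-ik\cdot X}.$$
By (15), Jensen's inequality, (16) and (18),
$$\mathcal Q_k(\omega;f)\le CV(\omega)\big(|k|^{-4}\|\nabla f_1\|^2+\|f_2\|^2\big)=CV(\omega)|k|^{-2}\|f\|_{(|k|)}^2 .\tag{23}$$
Now (22) and Lemma 2 give $|k|^2\Gamma_\kappa(k)\le C(|k|^{-2}+\mathcal E_\kappa(|k|))$. Lemma 3 and Proposition 6 yield (20).

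For (21), let $k'\ne k$ and $\varepsilon=|k-k'|/|k|$. The quadratic form $\mathcal Q_k$ has kernel
$$\mathcal K_k(x,y)=\mathbb E_\omega\,e^{-ik\cdot(X^\kappa(x)-\tilde X^\kappa(y))},$$
where $\tilde X^\kappa$ uses the same velocity and an independent copy of $B$.

Apply (17) with the flow $X^0$ and the amplitude $G=\mathbb E_Be^{-ik\cdot(X^\kappa-X^0)}$. By (16), this amplitude is regular uniformly for bounded $\kappa|k|^2$. Hence
$$|\mathcal K_k|+|\mathcal K_{k'}|\le C_AV(1+|k|r)^{-3}.$$
For the nearest lifts, $|X^\kappa(x)-\tilde X^\kappa(y)|\le R(r+\sqrt\kappa)$. So we also have
$$|\mathcal K_k-\mathcal K_{k'}|\le C_AV\varepsilon(1+|k|r).$$
Together these give $|\mathcal K_k-\mathcal K_{k'}|\le C_AV\varepsilon^{1/8}(1+|k|r)^{-5/2}$. By Schur's test,
$$|\mathcal Q_k(\omega;f)-\mathcal Q_{k'}(\omega;f)|\le C_AV(\omega)\,\varepsilon^{1/8}|k|^{-2}\|f\|^2 .$$

Apply this to $f=\Pi_L\varphi_t$ with $N=|k|$, noting that $\|\Pi_L\varphi_t\|\le L\|\varphi_t\|_{(N)}$. Bound the terms containing $(1-\Pi_L)\varphi_t$ by (23) and Cauchy–Schwarz. By Proposition 6, (8) holds with $M_n=1$. So (22) gives
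$$|k|^2|\Gamma_\kappa(k)-\Gamma_\kappa(k')|\le C_A\big(\varepsilon^{1/8}L^2+L^{-1}+|k|^{-2}\big).$$
Take $L=\varepsilon^{-1/24}$, and use $\varepsilon\ge1/|k|$. ∎

## 8. Proof of Theorem 1

*Convergence.* Let $N_n\to\infty$ and $\kappa_nN_n^2\to\sigma<\infty$. By Proposition 9, the lattice functions $k/N_n\mapsto N_n^2\,\Gamma_{\kappa_n}(k)$ are bounded and equicontinuous on compact subsets of $\mathbb R^2\setminus\{0\}$. By Propositions 5 and 7, every locally uniform subsequential limit is a density for the $\xi$-marginal of $(\chi/\lambda)m_\sigma$.

So the $\xi$-marginal of $m_\sigma$ has a continuous density $p_\sigma$, and the whole sequence converges locally uniformly to $(\chi/\lambda)p_\sigma$. Since $d\xi=e^{2\ell}d\ell\,d\theta$, formula (13) gives
$$e^{2\ell}p_\sigma(e^\ell\theta)\,d\theta=\mathbb E\big[\exp(-2\sigma e^{2\ell}I);\ \theta_0\in d\theta\big].$$
This holds for almost every $\ell$, and hence for every $\ell$ by continuity. Thus $\Phi(\theta,\sigma):=p_\sigma(\theta)$ satisfies (1).

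Taking $N_n=|k_n|$, we have shown that
$$|k_n|^2\,\Gamma_{\kappa_n}(k_n)\to\frac\chi\lambda\Phi(\theta,\sigma)\quad\text{whenever}\quad|k_n|\to\infty,\quad\frac{k_n}{|k_n|}\to\theta,\quad\kappa_n|k_n|^2\to\sigma .$$
Every $(\theta,\sigma)$ is such a limit, so a diagonal argument shows that $\Phi$ is jointly continuous. By (20), $\Phi(\theta,\sigma)\le C/(1+\sigma)$. So both terms in (2) tend to $0$ along sequences with $\kappa_n|k_n|^2\to\infty$. Every sequence has a subsequence of one of these two kinds, which proves (2).

*Positivity.* Fix $\sigma$ and $\xi\ne0$. By Propositions 5 and 7, $m_\sigma P_1^\sigma=m_\sigma$. The damping factor is positive, so the support of $m_\sigma$ is preserved by controlled trajectories of duration one. By Control 1, it contains a point $y_*=(0,x_*,\xi_*)$.

By Control 2, there is a control $w_0$, active only during $[0,\frac12]$, that steers $y_*$ to $(0,x_*,\xi)$. By (F), choose linearly independent $j_1,j_2\in F$, neither parallel to $\xi$. Let $w_1,w_2$ be the corresponding shear controls with $\int\alpha=1$, active on disjoint subintervals of $[\frac12,1]$.

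Decompose $W=W'+\zeta_1w_1+\zeta_2w_2$, where $\zeta$ is a nondegenerate Gaussian vector independent of $W'$. The path $w_0$ is Cameron–Martin orthogonal to $w_1$ and $w_2$. It therefore lies in the support of $W'$.

Write the endpoint $\xi_1$ as $\Xi(y,W',\zeta)$, where $y$ is the initial point. Then $\Xi(y_*,w_0,0)=\xi$. By (6), the columns of $\partial_\zeta\Xi$ at this point are $-(j_i^\perp\cdot\xi)j_i$, and they are linearly independent.

Apply the inverse function theorem with parameters. For $(y,W')$ near $(y_*,w_0)$, the image under $\Xi$ of the law of $\zeta$, restricted to a small ball, dominates a fixed positive multiple of Lebesgue measure on a fixed ball around $\xi$. This set of $(y,W')$ has positive measure, and the damping factor is bounded below there.

Since $m_\sigma=m_\sigma P_1^\sigma$, it follows that $p_\sigma\ge c>0$ almost everywhere near $\xi$. By continuity, $p_\sigma(\xi)>0$. Hence $\Phi>0$. ∎
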